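# Nakajima's theorem over the integers: Hilbert schemes of points and the derived Fock space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakajima and Grojnowski identified the rational cohomology of the Hilbert schemes $X^{[n]}$ of a surface with a Fock space. We prove an integral form of this theorem for every complex surface with finitely generated homology. The cochains of the $X^{[n]}$ form the *derived* Fock space on the cochains of $X$, and Nakajima's correspondences act as its creation and annihilation operators. This determines the groups $H^*(X^{[n]},\mathbb Z)$, including torsion, for all $n$. We deduce a mod $p$ Göttsche formula, the exact exponent of the torsion, an integral basis modulo torsion, and answers to two questions of Totaro.

## 1. Introduction

Let $X$ be a smooth complex surface, not necessarily compact or algebraic. Let $X^{[n]}$ be its Hilbert scheme (Douady space) of $n$ points and $\pi:X^{[n]}\to S^nX$ the Hilbert–Chow map. Coefficients are integral unless indicated. A *lattice* is a finitely generated free abelian group.

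### 1.1 Known results

For $i\ge1$, the incidence variety
$$Q_{n,i}=\{(\xi',x,\xi)\in X^{[n+i]}\times X\times X^{[n]}:\ \xi\subset\xi',\ \operatorname{Supp}(I_\xi/I_{\xi'})=\{x\}\}$$
has dimension $2n+i+1$. Read in its two directions, it defines maps
$$\mathfrak q_i:H^*(X\times X^{[n]})\to H^*(X^{[n+i]}),\qquad \mathfrak d_i:H^*(X^{[n+i]})\to H^*(X\times X^{[n]}).$$
These give operators $\mathfrak q_i(\alpha)$ for $\alpha\in H^*(X)$ and $\mathfrak d_i(c)$ for $c\in H_*(X)$. For quasi-projective $X$, Nakajima [N1] and Grojnowski [Gr] proved that they make $\bigoplus_nH^*(X^{[n]},\mathbb Q)$ the Fock space of a Heisenberg superalgebra. With the constants found by Ellingsrud and Strømme [ES], the main relation is
$$[\mathfrak d_i(c),\mathfrak q_j(\alpha)]=\delta_{ij}(-1)^{i-1}i\,\langle\alpha,c\rangle. \tag{1}$$
The character of the Fock space is Göttsche's product [Gö], evaluated at the Betti numbers of $X$:
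$$G(b_0,\dots,b_4)=\prod_{m\ge1}\frac{(1+t^{2m-1}q^m)^{b_1}(1+t^{2m+1}q^m)^{b_3}}{(1-t^{2m-2}q^m)^{b_0}(1-t^{2m}q^m)^{b_2}(1-t^{2m+2}q^m)^{b_4}}.$$
Göttsche and Soergel [GS] decomposed $R\pi_*\mathbb Q$, and de Cataldo and Migliorini [dCM] treated non-algebraic surfaces.

To my knowledge, the best results with integral or modular coefficients are the following.

- If $X$ is projective and $H^*(X)$ has no $p$-torsion, then $H^*(X^{[n]})$ has none (Totaro [T2], extending Markman [Mk]).
- If $X$ is projective and $b_1(X)=0$, there is an explicit basis of $H^*(X^{[n]})/\mathrm{torsion}$ (Li–Qin [LQ], extending Qin–Wang [QW]).
- For $n=2$, Totaro [T1] computed the mod 2 cohomology. Menet [Me] gave an integral basis for compact Kähler $X$ without 2-torsion.
- For $X=\mathbb C^2$, Braden and Mautner [BM] described the perverse sheaves on $S^nX$, constructible for the standard stratification, over any field.

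Totaro [T2] asked whether torsion-freeness extends to non-projective and noncompact surfaces. He also asked whether the graded group $H^*(X)$ determines the graded group $H^*(X^{[n]})$ when $H^*(X)$ has torsion.

### 1.2 New results

For a lattice $L$, let $F(L)=\bigoplus_nF_n(L)$ be the usual integral form of the Fock space. It is the commutative ring generated by elements $h_i(a)$ of weight $i$, for $i\ge1$ and $a\in L$, subject to
$$h_{a+b}(z)=h_a(z)h_b(z),\qquad h_a(z)=1+\sum_ih_i(a)z^i.$$
Define $p_i(a)$, which is additive in $a$, by $zh_a'(z)/h_a(z)=\sum_ip_i(a)z^i$. There are natural maps
$$\mu_i:L\otimes F_n(L)\to F_{n+i}(L),\qquad \partial_i:F_{n+i}(L)\to L\otimes F_n(L).$$
Here $\mu_i(a\otimes f)=p_i(a)f$, and $\partial_i$ is the derivation with $\partial_ih_a(z)=z^i\,a\otimes h_a(z)$.

For the rest of this section, **assume that $H_*(X)$ is finitely generated.** Choose a bounded chain complex of lattices in degrees $\geq 0$ that is homotopy equivalent to the chains of $X$, and let $C$ be its dual. Let $C^\bullet$ be the corresponding cosimplicial lattice. Let $T_\bullet$ be the simplicial lattice whose normalized complex is $\mathbb Z$ in degree 2. The *derived Fock space* consists of the normalized total complexes
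$$\mathbb F_n(C)=\operatorname{Tot}F_n(C^\bullet\otimes T_\bullet).$$
The maps $\mu_i,\partial_i$ induce morphisms $C[2]\otimes\mathbb F_n(C)\rightleftarrows\mathbb F_{n+i}(C)$.

**Theorem A.** *There are isomorphisms in the derived category of abelian groups*
$$R\Gamma(X^{[n]},\mathbb Z)[2n]\cong\mathbb F_n(C)\qquad(n\ge0)$$
*under which $\mathfrak d_i=\partial_i$ and $\mathfrak q_i=(-1)^{i-1}\mu_i$.*

Tensoring with $\mathbb Q$ gives Nakajima's theorem. We deduce Theorem A from an explicit description of $R\pi_*\mathbb Z$, valid for every complex surface (Theorem 7).

The derived Fock space can be written out. For $N\ge2$ define the Koszul complex
$$K_N^-=\mathbb Z[h_1,h_2,\dots]\otimes\textstyle\bigwedge[e_1,e_2,\dots],\qquad de_i=\text{coefficient of }z^i\text{ in }(1+h_1z+h_2z^2+\cdots)^N.$$
Here $h_i$ and $e_i$ have weight $i$ and cohomological degrees $2i$ and $2i-1$. Let $K_N^+$ be the complex whose part of weight $w$ is $\operatorname{Hom}(K^-_{N,w},\mathbb Z)[-4w]$.

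Only $H^2(X)$ and $H^3(X)$ can have torsion. Write $\operatorname{Tors}H^j(X)=\bigoplus_{N\in\mathcal N_j}\mathbb Z/N$, where $\mathcal N_j$ is a multiset of prime powers.

**Theorem B.** *Let $B$ be the bigraded free abelian group with Poincaré series $G(b_0(X),\dots,b_4(X))$ and zero differential. Then $R\Gamma(X^{[n]},\mathbb Z)$ is quasi-isomorphic to the part of weight $n$ of*
$$B\otimes\bigotimes_{N\in\mathcal N_2}K_N^-\otimes\bigotimes_{N\in\mathcal N_3}K_N^+.$$

Thus both of Totaro's questions have positive answers for all complex surfaces with finitely generated homology.

**Corollary C.** *Let $p$ be a prime and $\beta_j=\dim H^j(X,\mathbb F_p)$.*

(a) *The mod $p$ Poincaré polynomials satisfy*
$$\sum_nP_t(X^{[n]},\mathbb F_p)\,q^n=G(\beta_0,\dots,\beta_4)\prod_{m\ge1}\Bigg(\prod_{\substack{N\in\mathcal N_2\\ p\mid N}}\frac{1-t^{2mN}q^{mN}}{1+t^{2mN-1}q^{mN}}\prod_{\substack{N\in\mathcal N_3\\ p\mid N}}\frac{1-t^{2mN}q^{mN}}{1+t^{2mN+1}q^{mN}}\Bigg).$$

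(b) *If the $p$-primary torsion of $H^*(X)$ has exponent $p^k>1$, then that of $H^*(X^{[n]})$ has exponent exactly $p^{k+\lfloor\log_pn\rfloor}$ for every $n\ge1$.*

For a partition $\lambda$ with $k_i$ parts equal to $i$, put $z_\lambda=\prod_i i^{k_i}k_i!$ and $\mathfrak q_\lambda(\alpha)=\prod_j\mathfrak q_{\lambda_j}(\alpha)$. Let $m_\lambda$ be the monomial symmetric function, written as a polynomial in the power sums. Define operators on rational cohomology by
$$\mathfrak b_\lambda(\alpha)=\begin{cases}\mathfrak q_\lambda(\alpha)/z_\lambda&\deg\alpha=0,1,\\ m_\lambda\big|_{p_i=\mathfrak q_i(\alpha)}&\deg\alpha=2,\\ \mathfrak q_\lambda(\alpha)&\deg\alpha=3,4.\end{cases}$$

**Corollary D.** *Let $\alpha_1,\dots,\alpha_b$ be a homogeneous basis of $H^*(X)/\mathrm{torsion}$. The classes*
$$\mathfrak b_{\lambda^1}(\alpha_1)\cdots\mathfrak b_{\lambda^b}(\alpha_b)\,1,$$
*where $\sum_j|\lambda^j|=n$ and $\lambda^j$ has distinct parts whenever $\deg\alpha_j$ is odd, form a $\mathbb Z$-basis of $H^*(X^{[n]})/\mathrm{torsion}$.*

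This removes both hypotheses from the theorem of Li and Qin. We do not compute the cup product.

**Method.** We embed $R\pi_*\mathbb Z[2n]$ and an algebraically defined complex in the same perverse sheaf. Equality of the two images is a local statement, so it can be checked on $\mathbb P^1\times\mathbb C$. There an exact faithful functor reduces it to a theorem of Nakajima on symmetric functions.

The functor is a form of the hyperbolic restriction used in [MV] and [BM]. The use of non-additive derived functors follows Dold's work on symmetric products [D]. Kapranov and Schechtman [KSch] used bar constructions to produce perverse sheaves on symmetric products of $\mathbb C$.

## 2. The derived Fock functor

### 2.1 Elementary properties

The ring $F(\mathbb Z)=\Lambda$ is the ring of symmetric functions, and $F(L\oplus L')=F(L)\otimes F(L')$. So $F_n(L)$ is a lattice, and $F_1(L)=L$.

For a composition $\lambda$ of $n$ with $\ell$ parts, define $\sigma_\lambda:F_n(L)\to L^{\otimes\ell}$ by
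$$\sigma_\emptyset=1,\qquad\sigma_{(i,\nu)}=(1\otimes\sigma_\nu)\circ\partial_i.$$
We use three facts.

**(F1)** We have $F(L)\otimes\mathbb Q=\operatorname{Sym}\big(\bigoplus_ip_i(L\otimes\mathbb Q)\big)$ and $\partial_ip_j(a)=i\delta_{ij}\,a\otimes1$.

**(F2)** There is a natural perfect pairing $F_n(L)\otimes F_n(L^\vee)\to\mathbb Z$ for which $\partial_i$ is the transpose of $\mu_i$. Indeed, (F1) gives a natural rational pairing with this property. In dual bases it is a tensor power of the Hall pairing on $\Lambda$, which is perfect over $\mathbb Z$ [Mac, I.4]. The transpose of $\sigma_\lambda$ is $a_1\otimes\dots\otimes a_\ell\mapsto\prod_jp_{\lambda_j}(a_j)$. In particular, the $\sigma_\lambda$ are jointly injective.

**(F3)** Let $I\subset F(L)$ be the augmentation ideal. Since $h_i(a)$ is additive in $a$ modulo $I^2$, the part of weight $n$ of $I^\ell/I^{\ell+1}$ is
$$\bigoplus_{\lambda\vdash n,\ \ell(\lambda)=\ell}\ \bigotimes_i\operatorname{Sym}^{k_i(\lambda)}L.$$
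If $\lambda$ is a partition with $\ell$ parts, then $\sigma_\lambda$ kills $I^{\ell+1}$, by the Leibniz rule. On $I^\ell/I^{\ell+1}$ it is the projection to the summand $\lambda$, followed by the symmetrization maps $\operatorname{Sym}^kL\to L^{\otimes k}$.

### 2.2 Derived functors

A *bicomplex* will mean a bounded double complex of lattices in positions $(r,s)$ with $r,s\ge0$. Its commuting differentials go $(r,s)\to(r+1,s)$ along rows and $(r,s)\to(r,s-1)$ along columns. The total degree is $r-s$.

By the Dold–Kan correspondence, a bicomplex $D$ is the normalization of a cosimplicial simplicial lattice $\operatorname{DK}(D)$. For a tensor product $E$ of functors $F_k$, let $\mathbb LE(D)$ be the normalized total complex of $E(\operatorname{DK}D)$. The normalization is bounded in both directions, because the cross effects of $E$ of high order vanish [DP, §4]. Thus $\mathbb F_n(C)=\mathbb LF_n(D_C)$, where $D_C$ is $C$ placed in the row $s=2$.

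The Eilenberg–Zilber maps give natural quasi-isomorphisms $\mathbb LE(D)\otimes\mathbb LE'(D)\to\mathbb L(E\otimes E')(D)$. Hence $H^*\mathbb LF(D)$ is a graded commutative ring. Multiplication gives a quasi-isomorphism
$$\mathbb LF(D)\otimes\mathbb LF(D')\simeq\mathbb LF(D\oplus D'). \tag{2}$$

**Lemma 1.** (a) *If $D\to D'$ is a quasi-isomorphism on every row, or on every column, then $\mathbb LE(D)\to\mathbb LE(D')$ is a quasi-isomorphism.*

(b) *Translating $D$ by $(1,1)$ does not change $\mathbb LE(D)$, up to quasi-isomorphisms that are natural in $E$ and compatible with products.*

*Proof.* (a) In the column case, $\operatorname{DK}D\to\operatorname{DK}D'$ is a simplicial homotopy equivalence in each cosimplicial degree. Any functor applied degreewise preserves simplicial homotopies [D]. So we get a quasi-isomorphism on each column, and hence on total complexes. The row case is dual.

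(b) Let $R$ consist of copies of $\mathbb Z$ at $(0,0),(1,0),(1,1)$, with both differentials the identity. Projecting $R$ to its term $(0,0)$ gives a map $D\otimes R\to D$ whose kernel has exact columns. Projecting to the term $(1,1)$ gives a map from $D\otimes R$ to the translate of $D$ whose kernel has exact rows. Apply (a). ∎

We use the décalage isomorphisms of Quillen and Illusie [I, I.4.3.2.1]. For a simplicial lattice $A$, and compatibly with products,
$$\mathbb L\operatorname{Sym}^k(A[1])\simeq\mathbb L{\textstyle\bigwedge^k}(A)[k],\qquad \mathbb L\operatorname{Sym}^k(A[2])\simeq\mathbb L\Gamma^k(A)[2k]. \tag{3}$$
Here $\Gamma^k$ is the divided power functor. For a partition $\lambda$, put $\operatorname{Aut}\lambda=\prod_i\mathfrak S_{k_i(\lambda)}$.

**Lemma 2.** *Let $D$ be a lattice $L$ placed at $(0,s)$, with $s=1$ or $2$. The cohomology of $\mathbb LF_n(D)$ lies in the degrees $-s\ell$, and the maps $\sigma_\lambda$ give an isomorphism*
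$$H^{-s\ell}\,\mathbb LF_n(D)\cong\bigoplus_{\lambda\vdash n,\ \ell(\lambda)=\ell}(L^{\otimes\ell})^{\operatorname{Aut}\lambda}.$$
*Here $\operatorname{Aut}\lambda$ acts by permuting the factors, twisted by the sign character if $s=1$.*

*Proof.* Filter by powers of $I$. By (F3) and (3), the $\ell$-th graded piece has free cohomology, concentrated in degree $-s\ell$. By (F1) the filtration splits naturally over $\mathbb Q$. The spectral sequence therefore degenerates rationally, and hence integrally. So $H^{-s\ell}\mathbb LF_n(D)$ is the cohomology of the $\ell$-th graded piece.

By (F3), it remains to identify the map $\bigwedge^kL\to L^{\otimes k}$, or $\Gamma^kL\to L^{\otimes k}$, induced by symmetrization. Precomposed with the product map from $L^{\otimes k}$, it is the sum over $\mathfrak S_k$, with signs if $s=1$. The product map is rationally surjective. Our map is therefore the standard isomorphism onto the antisymmetric, or symmetric, tensors. ∎

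**Lemma 3.** (a) *Let $D=\mathbb Za$ be placed at $(j,2)$, with $0\le j\le4$. Then $H^*\mathbb LF(D)$ is free. A basis consists of the elements*
$$p_\lambda(a)/z_\lambda\quad(j=0,1),\qquad m_\lambda(a)\quad(j=2),\qquad p_\lambda(a)\quad(j=3,4),$$
*where $\lambda$ runs over all partitions for even $j$, and over partitions with distinct parts for odd $j$.*

(b) *Let $D$ be $\mathbb Z\xrightarrow{N}\mathbb Z$, placed at $(1,2)\to(2,2)$. Then $\mathbb LF_w(D)\simeq K^-_{N,w}[2w]$. If it is placed at $(2,2)\to(3,2)$, then $\mathbb LF_w(D)\simeq K^+_{N,w}[2w]$.*

*Proof.* (a) By Lemma 1 we may move $D$ to $(0,2),(0,1),(0,0),(1,0),(2,0)$ respectively. For $j=2$ we get $\Lambda$.

For $j=0,1$, Lemma 2 says that
$$(\sigma_\lambda):\mathbb LF_n(D)\to\bigoplus_\lambda(\operatorname{Tot}D)^{\otimes\ell(\lambda)}$$
is a quasi-isomorphism, where $\lambda\vdash n$ runs over the indicated partitions. By (F1), $\sigma_\lambda p_\nu(a)=\pm\delta_{\lambda\nu}z_\lambda a^{\otimes\ell(\lambda)}$. This gives the basis. Dualizing this quasi-isomorphism by (F2) gives the cases $j=4,3$.

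(b) In the first case, translate $D$ to $(0,1)\to(1,1)$. Consider the square with $\mathbb Z$ at $(0,1),(1,1),(0,0),(1,0)$, in which both arrows out of $(0,1)$ are $N$ and both arrows into $(1,0)$ are $1$. Its quotient by the exact row $s=0$ is $D$. Its quotient by the exact column $r=1$ is the bicomplex $D'$ given by $N:(0,1)\to(0,0)$. By Lemma 1, $\mathbb LF(D)\simeq\mathbb LF(D')$.

The simplicial lattice $\operatorname{DK}D'$ is the nerve of the action of $\mathbb Z$ on $\mathbb Z$ by translation through multiples of $N$. The functor $F$ takes direct sums to tensor products and addition to multiplication. So $F(\operatorname{DK}D')$ is the bar construction for $\mathbb Z\otimes^{\mathbb L}_\Lambda\Lambda$, where $\Lambda$ acts on itself through $h(z)\mapsto h(z)^N$. The Koszul resolution of $\mathbb Z$ over $\Lambda$ now gives $K_N^-$, with the stated shifts.

In the second case, translate $D$ to $(0,0)\to(1,0)$. This is the dual of $D'$, so (F2) applies. ∎

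## 3. Two perverse sheaves on the symmetric product

In this section $X$ is any complex surface. For $\lambda\vdash n$, let $S_\lambda\subset S^nX$ be the stratum of cycles $\sum\lambda_jx_j$ with distinct $x_j$. It has complex dimension $2\ell(\lambda)$.

Let $\operatorname{Perv}(S^nX)$ be the abelian category of perverse sheaves of $\mathbb Z$-modules constructible for this stratification [BBD]. Its objects $P$ are characterized by
$$i_\lambda^*P\in D^{\le-2\ell(\lambda)},\qquad i_\lambda^!P\in D^{\ge-2\ell(\lambda)}, \tag{4}$$
where $i_\lambda$ is the inclusion of $S_\lambda$.

Let $u_i:X\times S^nX\to S^{n+i}X$ be the finite map $(x,\zeta)\mapsto ix+\zeta$. The functor
$$\mathsf A_iP=u_{i*}(\mathbb Z_X[2]\boxtimes P)$$
is exact on perverse sheaves. For a composition $\lambda$ with $\ell$ parts, put
$$\mathcal T_\lambda=\mathsf A_{\lambda_1}\cdots\mathsf A_{\lambda_\ell}\mathbb Z=u_{\lambda*}\mathbb Z_{X^\ell}[2\ell],\qquad u_\lambda(x_1,\dots,x_\ell)=\sum\lambda_jx_j.$$

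### 3.1 The geometric sheaf

The space $X^{[n]}$ is a complex manifold of dimension $2n$. The map $\pi$ is proper, and it is locally trivial over $S_\lambda$ with fibres of dimension $n-\ell(\lambda)$; see [dCM]. So $\pi$ is semismall, and both
$$\mathcal P_n=R\pi_*\mathbb Z[2n]$$
and $R\pi_*\mathbb F_p[2n]$ are perverse. In particular, multiplication by any prime $p$ is a monomorphism of $\mathcal P_n$.

Let $f_k:M_k\to S$, for $k=1,2$, be proper maps from complex manifolds of dimensions $d_k$. Adjunction and base change give
$$\operatorname{Hom}(Rf_{1*}\mathbb Z[d_1],Rf_{2*}\mathbb Z[d_2])=H^{BM}_{d_1+d_2}(M_1\times_SM_2),$$
and a class acts on cohomology as the usual correspondence [CG, §8.6]. Hence $[Q_{n,i}]$ defines morphisms
$$\mathfrak q_i:\mathsf A_i\mathcal P_n\to\mathcal P_{n+i},\qquad\mathfrak d_i:\mathcal P_{n+i}\to\mathsf A_i\mathcal P_n,$$
which induce the operators of §1.1.

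### 3.2 The algebraic sheaf

Let $\lambda$ be a possibly empty composition with $\ell$ parts, and let $n=|\lambda|+m$. Consider the functor
$$E(L)=E_{\lambda,m}(L)=L^{\otimes\ell}\otimes F_m(L).$$
For a finite set $J$, grade $E(L^J)$ by the effective zero-cycles $\zeta\in S^nJ$. To do so, give the $j$-th copy of $L$ in the $k$-th tensor factor the weight $\lambda_k\cdot j$, and use $F(L^J)=\bigotimes_{j\in J}F(L)$.

The component $E(L)_\zeta$ does not change if $J$ is replaced by the support of $\zeta$. For example, if $\zeta=\sum n_j\cdot j$, then $F_n(L)_\zeta=\bigotimes_jF_{n_j}(L)$. For a map $g:J'\to J$, the homomorphism $E(g^*):E(L^J)\to E(L^{J'})$ consists of maps
$$E(L)_{g_*\zeta'}\to E(L)_{\zeta'},\qquad\zeta'\in S^nJ'. \tag{5}$$
These are compatible with composition of maps of sets.

The sets $W=\prod_jS^{n_j}U_j$, with disjoint connected open sets $U_j\subset X$ and $n_j\ge1$, form a basis of the topology of $S^nX$. Assign to $W$ the group $E(L)_{\sum n_j\cdot j}$. If $W'\subset W$, then each $U'_k$ lies in a unique $U_j$, and (5) gives a restriction map.

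Let $\mathcal E(L)$ be the associated sheaf. Its stalk at $\zeta$ is $E(L)_\zeta$, and it is locally constant on strata. Let $\mathcal S(E)$ be the normalized complex of the simplicial sheaf $\mathcal E(T_\bullet)$, and put
$$\mathcal F_n=\mathcal S(F_n).$$

The preimage $u_i^{-1}W$ is the disjoint union of the sets $U_j\times W_j$ with $n_j\geq i$, where $W_j$ is obtained from $W$ by lowering $n_j$ by $i$. It follows that $\mathcal E_{(i,\nu),m}(L)=u_{i*}(L_X\boxtimes\mathcal E_{\nu,m}(L))$. The Eilenberg–Zilber map therefore gives a natural isomorphism
$$\mathsf A_i\,\mathcal S(E_{\nu,m})\cong\mathcal S(E_{(i,\nu),m}).$$
In particular, $\mathcal S(E_{\lambda,0})\cong\mathcal T_\lambda$. The transformations $\mu_i,\partial_i,\sigma_\lambda$ preserve the gradings by zero-cycles, so they induce
$$\mu_i:\mathsf A_i\mathcal F_n\to\mathcal F_{n+i},\qquad\partial_i:\mathcal F_{n+i}\to\mathsf A_i\mathcal F_n,\qquad\sigma_\lambda:\mathcal F_n\to\mathcal T_\lambda.$$
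All constructions in §3.1 and §3.2 commute with restriction to open subsets of $X$.

**Lemma 4.** *The complex $\mathcal F_n$ is perverse.*

*Proof.* Apply Lemma 2 with $s=2$ and $L=\mathbb Z^J$, and take the component of a cycle $\zeta$. This shows, stalk by stalk, that $\mathcal F_n$ has cohomology only in even degrees, and that the $\sigma_\lambda$ identify
$$\mathcal H^{-2\ell}(\mathcal F_n)=\bigoplus_{\lambda\vdash n,\ \ell(\lambda)=\ell}(u_{\lambda*}\mathbb Z)^{\operatorname{Aut}\lambda}.$$
Each summand is the direct image, under a finite map, of the constant sheaf on $V=X^\ell/\operatorname{Aut}\lambda$. Perverse sheaves are closed under extensions and finite direct images. So it suffices to prove that $\mathbb Z_V[2\ell]$ is perverse. The condition on stalks is clear.

Near any point, $V$ looks like $\prod_{j=1}^dS^{k_j}\mathbb C^2$ at the origin, with $k_j\ge1$ and $\sum k_j=\ell$. The point lies in a stratum of complex dimension $2d$. We must show that the local cohomology vanishes below degree $2\ell+2d$.

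The local homology of the cone $S^k\mathbb C^2$ at its vertex is
$$\widetilde H_*\big((\mathbb S^4)^{\wedge k}/\mathfrak S_k\big)=H_*\,\mathbb L\operatorname{Sym}^k(\mathbb Z[4])=H_{*-2k}\,\Gamma^k(T_\bullet),$$
where $\mathbb S^4$ is the sphere and we used (3). This vanishes below degree $2k+2$, because $T_0=T_1=0$. The Künneth and universal coefficient theorems finish the proof. ∎

**Proposition 5.** *If $H_*(X)$ is finitely generated and $C$ is as in §1.2, then*
$$R\Gamma(S^nX,\mathcal S(E))\cong\mathbb LE(D_C).$$
*This is compatible with $\mu_i,\partial_i,\sigma_\lambda$, and it takes cross products to Eilenberg–Zilber products.*

*Proof.* Choose a locally finite triangulation of $X$ and label its vertices by distinct integers. Let $X_\bullet$ be the resulting simplicial set. Then $S^nX$ is the realization of $S^nX_\bullet$.

Along the vertices of a nondegenerate simplex of $S^nX_\bullet$, the sum of the $n$ labels strictly increases. These vertices are therefore distinct, and the realization is a regular cell complex.

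Let $\zeta=\sum n_j\gamma_j$ be a nondegenerate $r$-simplex, with distinct $\gamma_j\in X_r$. For $v$ in the open standard simplex, the points $\gamma_j(v)$ are distinct. So $\mathcal E(L)$ is constant on the open cell $\zeta$, with stalk $E(L)_\zeta$. The map from the stalk on a face to the stalk on $\zeta$ is (5), applied to the face map $X_r\to X_{r-1}$.

The cellular cochain complex computes $R\Gamma(S^nX,\mathcal E(L))$. By the previous paragraph, it is the normalized complex of the cosimplicial group
$$[r]\mapsto\prod_{\zeta\in S^nX_r}E(L)_\zeta=E^\sharp\big(L^\vee\otimes\mathbb Z[X_r]\big)^\vee.$$
Here $E^\sharp(A)=E(A^\vee)^\vee$ for lattices $A$, and $E^\sharp$ is extended to all free abelian groups by direct limits.

The simplicial group $\mathbb Z[X_\bullet]$ is homotopy equivalent to $(C^\bullet)^\vee$. So the displayed cosimplicial group is homotopy equivalent to $E(L\otimes C^\bullet)$, naturally in $L$ and $E$. Now take $L=T_\bullet$.

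Finally, the cellular complex of a sheaf $u_{i*}(L_X\boxtimes\mathcal E'(L))$ is that of $L_X\boxtimes\mathcal E'(L)$ on the simplicial set $X_\bullet\times S^{n-i}X_\bullet$. On the latter, the cross product is the Eilenberg–Zilber product. ∎

## 4. An exact faithful functor

Let $Y=\mathbb P^1\times\mathbb C$. Fix $d\ge n$ disjoint open discs $\Delta_j\subset\mathbb C$, and put $Y'=\bigsqcup_{j=1}^d\mathbb P^1\times\Delta_j\subset Y$. For $P\in\operatorname{Perv}(S^nY)$, define
$$\Phi(P)=H^0(S^nY',P).$$

**Lemma 6.** *The functor $\Phi$ is exact and faithful.*

*Proof.* The components of $S^nY'$ are the spaces $Z=\prod_jS^{n_j}(\mathbb P^1\times\Delta_j)$ with $\sum n_j=n$.

*Exactness.* Fix $Z$. Identify each $\Delta_j$ with $\mathbb C$ by a diffeomorphism, and use coordinates $(x,y)\in\mathbb P^1\times\mathbb C$. Define:

- $Z^\circ$, the open set of cycles all of whose points have $x\ne\infty$;
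- $\overline Z^+$, the set of cycles all of whose points have $y=0$, and $Z^+=\overline Z^+\cap Z^\circ$;
- $Z^-$, the set of cycles all of whose points have $x=0$.

Scaling $x$ and $y$ gives an action of $\mathbb R_{>0}^2$ on $Z$ that preserves the strata. The map $\sum|y|^2:Z\to[0,\infty)$ is proper and equivariant, so the direct image of $P$ has locally constant cohomology on $(0,\infty)$. Hence
$$R\Gamma(Z,P)=R\Gamma(\overline Z^+,P). \tag{6}$$

A stratum of cycles with $\ell$ distinct points has real dimension $4\ell$. It meets each of $Z^+$ and $Z^-$ in a submanifold of real dimension $2\ell$. It meets $\overline Z^+\setminus Z^+$ in real dimension $2\ell-2$. Filtering by strata and using (4), we get
$$R\Gamma(\overline Z^+\setminus Z^+,P)\in D^{\le-2},\qquad R\Gamma_c(Z^+,P)\in D^{\le0},\qquad R\Gamma_{Z^-}(Z^\circ,P)\in D^{\ge0}.$$
The first estimate and (6) give $H^0(Z,P)=H^0_c(Z^+,P)$.

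The second and third complexes are isomorphic. This is an instance of Braden's hyperbolic localization [Br], and here it has a short direct proof. The map
$$\rho=\Big(\sum|x|^2,\sum|y|^2\Big):Z^\circ\to[0,\infty)^2$$
is proper and equivariant. So $\mathcal G=R\rho_*P$ has locally constant cohomology on each of the four orbits in the quadrant. Our two complexes are
$$R\Gamma_c\big([0,\infty)\times\{0\},\mathcal G\big)\quad\text{and}\quad R\Gamma_{\{0\}\times[0,\infty)}\big([0,\infty)^2,\mathcal G\big).$$
Each is the homotopy fibre of the generization map $\mathcal G_{(0,0)}\to\mathcal G_{(1,0)}$.

Thus $R\Gamma_c(Z^+,P)$ is concentrated in degree $0$ for every perverse $P$, and $\Phi$ is exact.

*Faithfulness.* By exactness, it suffices to show that $P\ne0$ implies $\Phi(P)\ne0$. Among the partitions with $P|_{S_\lambda}\ne0$, choose $\lambda$ with the largest number $\ell$ of parts. Take the component $Z$ with $(n_j)=(\lambda_1,\dots,\lambda_\ell,0,\dots,0)$.

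Every cycle in $Z$ has at least $\ell$ distinct points. So $P|_Z$ is supported on the closed stratum $\prod_{j\le\ell}(\mathbb P^1\times\Delta_j)$, which is simply connected. By (4), it is a shifted constant sheaf $A[2\ell]$ there. We have $A\ne0$, because $S_\lambda\subset S^nY$ is connected. Therefore
$$H^0(Z,P)=H^{2\ell}\big((\mathbb P^1)^\ell,A\big)=A\ne0.\qquad∎$$

## 5. The comparison theorem

Besides relation (1) for $Y$, we need the following result. Let $c=[\mathbb P^1\times\{0\}]\in H_2(Y)$.

**Theorem** (Nakajima [N2, Theorem 9.14], [N3, §4]). *The compact variety $\pi^{-1}(S^n(\mathbb P^1\times\{0\}))\subset Y^{[n]}$ has pure dimension $n$, with irreducible components $L^\lambda$ indexed by the partitions of $n$. Under $[L^\lambda]\mapsto m_\lambda$, the transpose of $\mathfrak d_i(c)$ acts on $\bigoplus_nH_{2n}(Y^{[n]},\mathbb Q)$ as multiplication by $p_i$.*

This transpose is Nakajima's operator $P_C[-i]$. As in (6), $Y^{[n]}$ has the integral homology of this compact variety. So its homology vanishes above degree $2n$, and the $[L^\lambda]$ form a $\mathbb Z$-basis in degree $2n$. We obtain an integral isomorphism
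$$\bigoplus_nH_{2n}(Y^{[n]})\cong\Lambda. \tag{7}$$

**Theorem 7.** *For every complex surface $X$, there is a unique family of isomorphisms $\theta_n:\mathcal P_n\to\mathcal F_n$ with $\theta_0=1$ and*
$$\partial_i\circ\theta_{n+i}=\mathsf A_i(\theta_n)\circ\mathfrak d_i. \tag{8}$$
*It also satisfies*
$$\theta_{n+i}\circ\mathfrak q_i=(-1)^{i-1}\mu_i\circ\mathsf A_i(\theta_n). \tag{9}$$

*Proof.* Define $\tau_\lambda:\mathcal P_n\to\mathcal T_\lambda$ by $\tau_\emptyset=1$ and $\tau_{(i,\nu)}=\mathsf A_i(\tau_\nu)\circ\mathfrak d_i$. Let $\mathcal T_n=\bigoplus_\lambda\mathcal T_\lambda$, summed over all compositions of $n$. We have two morphisms of perverse sheaves,
$$\mathcal P_n\xrightarrow{\ \tau\ }\mathcal T_n\xleftarrow{\ \sigma\ }\mathcal F_n.$$
We claim that they are monomorphisms with the same image.

**Step 1: reduction to $Y$.** The claim is local on $S^nX$. Each point has a neighbourhood $S^nU$, where $U$ is a finite disjoint union of coordinate balls. Such a $U$ is biholomorphic to an open subset of $Y$. So we may assume $X=Y$. By Lemma 6, it suffices to show that $\Phi\tau$ and $\Phi\sigma$ are injective with the same image.

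Put $M=H^2(Y')\cong\mathbb Z^d$. By the Künneth theorem, $\Phi\mathcal T_\lambda=M^{\otimes\ell(\lambda)}$.

**Step 2: the algebraic side.** Apply Proposition 5 to $Y'$. We may take $D_C=D_0\oplus D_2$, with $H^0(Y')$ placed at $(0,2)$ and $M$ placed at $(2,2)$.

By Lemma 1, $\mathbb LE(D_2)\simeq E(M)$, concentrated in degree $0$. By Lemma 2, $\mathbb LF_k(D_0)$ has cohomology only in degrees $\le-2$ when $k\ge1$. By (2), the projection $D_C\to D_2$ therefore induces
$$\Phi\,\mathcal S(E)\cong E(M)\qquad\text{for each }E=E_{\lambda,m}.$$
This is natural in $E$ and compatible with products, so for $m=0$ it is the Künneth identification. Hence $\Phi\sigma$ is the map
$$(\sigma_\lambda):F_n(M)\to\bigoplus_\lambda M^{\otimes\ell(\lambda)}, \tag{10}$$
which is injective by (F2).

**Step 3: the geometric side.** As in (6), restriction from $Y^{[m]}$ to $(\mathbb P^1\times\Delta_j)^{[m]}$ is an isomorphism on cohomology. It commutes with $\mathfrak q_i$ and $\mathfrak d_i$, since these come from morphisms of sheaves. Moreover,
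$$\bigsqcup_nY'^{[n]}=\prod_{j=1}^d\ \bigsqcup_m(\mathbb P^1\times\Delta_j)^{[m]}.$$
If $c_j\in H_2(Y')=M^\vee$ is the class of the $j$-th copy of $\mathbb P^1$, then $\mathfrak d_i(c_j)$ acts only on the $j$-th factor.

By (7) and the Künneth theorem in top degree,
$$\bigoplus_nH_{2n}(Y'^{[n]})=\Lambda^{\otimes d}=F(M^\vee),$$
and the transpose of $\mathfrak d_i(c_j)$ is multiplication by $p_i(c_j)$.

The group $\Phi\mathcal P_n=H^{2n}(Y'^{[n]})$ is torsion-free, because $\Phi$ is exact and every prime acts injectively on $\mathcal P_n$. It is therefore the dual of $H_{2n}(Y'^{[n]})$. By (F2), it is identified with $F_n(M)$, and $\mathfrak d_i$ is identified with $\partial_i$. So $\Phi\tau$ is also the map (10). This proves the claim.

**Step 4: construction of $\theta$.** For any $X$, the claim gives a unique isomorphism $\theta_n$ with $\sigma\theta_n=\tau$. The morphism $\mathsf A_i(\sigma)$ is a monomorphism. After composition with it, both sides of (8) have the components $\tau_{(i,\nu)}$. This proves (8). Conversely, (8) implies $\sigma\theta_n=\tau$ by induction, which gives uniqueness.

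**Step 5: creation operators.** Equality of two morphisms of perverse sheaves is also local. So it suffices to prove (9) for $X=Y$ after applying $\Phi$, with $d\ge n+i$.

Use $\theta$ and Step 2 to identify $\bigoplus_mH^{2m}(Y'^{[m]})$ with $F(M)$. Then $\Phi\mathsf A_i\mathcal P_n=M\otimes F_n(M)$. For $\alpha\in M$, consider the operator
$$\delta=\mathfrak q_i(\alpha)-(-1)^{i-1}p_i(\alpha)$$
on $F(M)$. Relation (1) holds for $Y$, and hence for $Y'$ by the product decomposition of Step 3. Together with (8) and (F1), it shows that $\delta$ commutes with all the contractions $\partial_j(c)$, for $c\in M^\vee$.

The operator $\delta$ raises weight by $i>0$. By (F1), an element of positive weight that is killed by all $\partial_j(c)$ is zero. Induction on the weight gives $\delta=0$. ∎

**Proof of Theorem A.** Apply $R\Gamma$ to Theorem 7 and use Proposition 5. ∎

## 6. The explicit consequences

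**Proof of Theorem B.** We may choose $C$ to be a direct sum of the following complexes:

- $b_j(X)$ copies of $\mathbb Z$ in degree $j$, for $0\le j\le4$;
- one complex $\mathbb Z\xrightarrow{N}\mathbb Z$ in degrees $(j-1,j)$ for each $N\in\mathcal N_j$, for $j=2,3$.

Apply Theorem A, formula (2) and Lemma 3. After undoing the shift by twice the weight, $p_m(a)$ has degree $2m+j-2$ when $a$ has degree $j$. So the summands of the first kind contribute $B$, and those of the second kind contribute the complexes $K_N^\mp$. ∎

We record one property of $K_N^-$. Write $h=1+\sum h_iz^i$ and $e=\sum e_iz^i$, so that $de=h^N-1$. Let $\eta$ be the odd derivation with $\eta(e)=0$ and $\eta(h)=h^{1-N}ze'$. Then
$$(d\eta+\eta d)h=Nzh',\qquad(d\eta+\eta d)e=Nze'.$$
Since $d\eta+\eta d$ is a derivation, it equals $Nw$ in weight $w$. Dualizing as well, we find:
$$\text{multiplication by }Nw\text{ is null-homotopic on }K^\pm_{N,w}. \tag{11}$$

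**Proof of Corollary C.** (a) If $p\nmid N$, the elements $de_i$ are polynomial generators of $\mathbb F_p[h_1,h_2,\dots]$. So $K_N^\pm\otimes\mathbb F_p$ is acyclic in positive weights.

If $N$ is a power of $p$, then $h^N=1+\sum_ih_i^Nz^{iN}$ modulo $p$. Hence
$$H^*(K_N^-\otimes\mathbb F_p)=\mathbb F_p[h_1,h_2,\dots]/(h_1^N,h_2^N,\dots)\otimes\textstyle\bigwedge[e_j:N\nmid j].$$
Its Poincaré series is
$$\prod_{m\geq1}\frac{1+t^{2m-1}q^m}{1-t^{2m}q^m}\cdot\frac{1-t^{2mN}q^{mN}}{1+t^{2mN-1}q^{mN}}.$$
The first fraction accounts for the contribution of $\mathbb Z/N\subset H^2(X)$ to $\beta_1$ and $\beta_2$. For $K_N^+$, the exponents $2m-1$ and $2mN-1$ become $2m+1$ and $2mN+1$, and the first fraction accounts for $\beta_2$ and $\beta_3$. Multiplying these series gives the formula.

(b) Localize at $p$. By the proof of (a), the factors with $p\nmid N$ are acyclic in positive weights. The remaining complex of weight $n$ is the direct sum of the free group $B_n$ and of tensor products that contain a factor $K^\pm_{N,w}$ with $N\mid p^k$ and $1\le w\le n$. By (11), the torsion is killed by $p^{k+\lfloor\log_pn\rfloor}$.

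For the lower bound, take $N=p^k$ and $w=p^r$, with $r=\lfloor\log_pn\rfloor$. Map $\Lambda$ onto the divided power algebra $\bigoplus_i\mathbb Z\,x^i/i!$ by $h_i\mapsto x^i/i!$. Then $de_j\mapsto N^jx^j/j!$. So the group $H^{2w}(K^-_{N,w})$, which is the part of weight $w$ of $\Lambda/(de_1,de_2,\dots)$, surjects onto
$$\mathbb Z\Big/\Big(N^j\tbinom wj:\ 1\le j\le w\Big).$$
The $j$-th generator of this ideal has $p$-adic valuation $kj+r-v_p(j)\ge k+r$, and the first generator is $p^{k+r}$. Thus the finite group $H^*(K^-_{N,w})$ has an element of order $p^{k+r}$. By duality, so does $H^*(K^+_{N,w})$.

Since $b_0(X)\ge1$, we have $B_{n-w}\ne0$. So a shift of one of these two complexes is a direct summand in weight $n$. ∎

**Proof of Corollary D.** In the proof of Theorem B, choose the rank one summands of $C$ so that their generators represent $\alpha_1,\dots,\alpha_b$. By (11), the other summands contribute only torsion in positive weights.

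By (2), multiplication therefore identifies $\bigoplus_nH^*(X^{[n]})/\mathrm{torsion}$ with the tensor product of the groups in Lemma 3(a), one for each $\alpha_j$. By Theorem A, $\mathfrak q_i(\alpha)$ is multiplication by $(-1)^{i-1}p_i(\alpha)$. When $\deg\alpha\ne2$, these signs change the basis elements only by signs. When $\deg\alpha=2$, the substitution $p_i\mapsto(-1)^{i-1}p_i$ is the standard involution of $\Lambda$ [Mac, I.2], so it carries the $m_\lambda$ to another $\mathbb Z$-basis. ∎

**Example.** Let $X$ be an Enriques surface, so that $\mathcal N_2=\mathcal N_3=\{2\}$. The torsion of $H^*(X^{[n]})$ has exponent $2^{1+\lfloor\log_2n\rfloor}$. The cohomology of $K_2^-$ is $\mathbb Z/2$ in weight one and $\mathbb Z/4$ in weight two. With $A=(\mathbb Z/2)^{11}\oplus\mathbb Z/4$, the groups $H^0,\dots,H^8$ of $X^{[2]}$ are
$$\mathbb Z,\quad0,\quad\mathbb Z^{11}\oplus\mathbb Z/2,\quad\mathbb Z/2,\quad\mathbb Z^{66}\oplus A,\quad A,\quad\mathbb Z^{11}\oplus\mathbb Z/2,\quad\mathbb Z/2,\quad\mathbb Z.$$
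The mod 2 Betti numbers are $1,1,13,13,90,13,13,1,1$. For a surface with the same Betti numbers and $\mathcal N_2=\mathcal N_3=\{4\}$, the middle three are $14,92,14$.

Both answers agree with [T1, Theorem 2.1], which gives an independent check. The example table in the arXiv version of [T1] lists $15,94,15$ for the Enriques surface, but this appears to be a sign slip. By that theorem, the nonzero $\operatorname{Sq}^1$ enlarges the kernel of the Gysin map from the exceptional divisor by one dimension in each of degrees 2 and 3. By the localization sequence, this *lowers* $14,92,14$ by $1,2,1$.
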